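\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sms}{\smallsetminus}
\theoremstyle{definition}
\newtheorem{Defi}{Definition}[section]
\newtheorem{Question}[Defi]{Question}
\theoremstyle{plain}
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}

\title{Integral solutions of algebraic differential equations in the unit disc}
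\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a mirror map with integer coefficients which is meromorphic in
the unit disc is a modular function for a congruence subgroup. More generally,
integral power series of moderate growth which are built from the periods of a
one-parameter family are algebraic over the quasimodular forms. For such
families this answers the question of Zudilin and Fonseca whether Nesterenko's
method has nonmodular applications. The proof rests on a result for arbitrary
algebraic differential equations: if $f$ is an integral solution of moderate
growth and $\zeta$ is a root of unity, then $f(\zeta q)$ is algebraic over the
differential field generated by $f$.
\end{abstract}
\subjclass[2020]{Primary 11J91; Secondary 11F03, 12H05, 14J33}
\keywords{Mirror maps, algebraic differential equations, Nesterenko's method}
\maketitle

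Let $f_1,\ldots,f_m\in\ZZ[[q]]$ be power series which satisfy a system of
algebraic differential equations and grow slowly in the unit disc. The standard
example is the triple of Eisenstein series $E_2,E_4,E_6$. Nesterenko's theorem
on the algebraic independence of their values (\cite{Nes}) uses little more
than these properties, so another system of this kind could yield a new
transcendence theorem (\cite{Phi}, \cite{Fon}). Zudilin (\cite{Zud03}) asked
whether there is one which is unrelated to modular forms. Fonseca (\cite{Fon},
\S~1) made the question precise, replacing polynomial growth of the
coefficients by {\em moderate growth} in the sense of Nevanlinna theory
(Definition~\ref{moddef}).

The natural candidates come from mirror symmetry (\cite{Zud00}). One takes a
one-parameter family of varieties and expands the parameter, the periods and
their derivatives in $q=e^{2\pi i\tau}$, where $\tau$ is a quotient of two
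periods. The resulting series satisfy algebraic differential equations, and
many of them have integer coefficients. What is hard to control is their radius
of convergence.

In this paper we prove that no system of this type is new. Let $\cE$ be the
field generated by the solutions of a Fuchsian linear system over $\CC(x)$
whose differential Galois group has semisimple identity component. For example,
the periods of a smooth projective family over a curve lie in such a field.

\bigskip\noindent{\bf Theorems \ref{modthm} and \ref{quasithm}.} {\em Let
$t\in\ZZ[[q]]$ be nonconstant and meromorphic in the unit disc. Suppose that
$\tau$, as a function of $x=t(q)$, lies in $\cE$.
\begin{itemize}
\item[(a)] The series $t$ is a modular function for a congruence subgroup of
$\SL_2(\ZZ)$.
\item[(b)] If $f\in\ZZ[[q]]$ has moderate growth in the unit disc and lies in
$\cE$ as a function of $x$, then $f$ is algebraic over $\CC(E_2,E_4,E_6)$.
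\end{itemize}}

\bigskip
Part (a) has no growth hypothesis, and the order of the system is arbitrary.
It implies that an integral mirror map which is not modular has radius of
convergence less than $1$ (Corollary~\ref{mirrorcor}).

The arithmetic input is a property of all differentially algebraic series. We
write $\theta=q\,{\rm d}/{\rm d}q$ and
$\CC\langle f\rangle=\CC(f,\theta f,\theta^2f,\ldots)$.

\bigskip\noindent{\bf Theorem \ref{twistthm}} (case of $\ZZ$). {\em Let
$f\in\ZZ[[q]]$ be differentially algebraic and of moderate growth in the unit
disc. For every root of unity $\zeta$, the series $f(\zeta q)$ is algebraic
over $\CC\langle f\rangle$.}

\bigskip
Hence every system to which Nesterenko's method applies has infinitely many
algebraic self-correspondences (Corollary~\ref{heckecor}). For $E_2,E_4,E_6$
these are Hecke correspondences. We do not settle the question of Zudilin and
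Fonseca in full: for general nonlinear systems, and for families with several
parameters, we obtain the correspondences but no classification.

To prove Theorem~\ref{twistthm} we take $\zeta$ of $p$-power order. Modulo
$(\zeta-1)^k$, the series $f(\zeta q)$ is then a linear combination of the
first $k$ derivatives of $f$. This makes a certain determinant more divisible
than its size permits. In \S~\ref{periodsec} we show that the function $t$ of
Theorem~\ref{modthm} is a covering map outside a finite set and automatically
has moderate growth. In \S~\ref{fuchssec} we use the correspondences to
identify this covering with the uniformization of an arithmetic orbifold.

\bigskip\noindent
Zudilin (\cite{Zud00}) examined hypergeometric mirror maps, and could verify
Nesterenko's hypotheses only in modular cases. Krattenthaler and Rivoal
(\cite{KR}) studied the analytic continuation and the radius of convergence of
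certain families of hypergeometric mirror maps. Doran (\cite{Dor})
characterized modular mirror maps of elliptic and K3 families by conditions on
the differential equation. Calegari, Dimitrov and Tang (\cite{CDT}) proved that
a modular form with integer coefficients for a subgroup of finite index of
$\SL_2(\ZZ)$ is a congruence form. In our situation no group is given in
advance, and we use their theorem only in the last step.

Our argument borrows several known ideas. The operators $\binom{\theta}{k}$
occur in Katz's work on $p$-adic modular forms (\cite{Katz}). Playing the
divisibility of a determinant against its size is the method of Bombieri--Pila
and Heath-Brown (\cite{BP}, \cite{HB}). Bounding the size by the Nevanlinna
characteristic follows Bost, Randriambololona and Fonseca (\cite{Fon}). We also
rely on the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo
(\cite{BCFN}).

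\section{A multiplicity estimate}\label{multsec}

A series $f\in\CC[[q]]$ is {\em differentially algebraic} if
$\CC\langle f\rangle$ has finite transcendence degree. In this section we bound
the order of vanishing of a polynomial in such series. Sharp bounds are known
under Nesterenko's $D$-property (\cite{Nes}, \cite{Bin}). A polynomial bound
suffices for us, and it needs no hypothesis. The proof is a quantitative form
of van der Hoeven's zero test (\cite{vdH}, see also \cite{DL}).

Let $\cL=\CC[\lambda][[q]]$, with $\theta\lambda=1$, and let $v$ be the order
in $q$. Note that $v(\theta g)\geq v(g)$. For $Q\in\CC[q,Y_0,\ldots,Y_j]$ and
$g\in\cL$ we write $Q(g)=Q(q,g,\theta g,\ldots,\theta^jg)$. We let $\theta$ act
on polynomials by $\theta Y_i=Y_{i+1}$.

\begin{Lemma}\label{newtonlem}
Let $f\in\CC[[q]]$, and suppose that
$\mu=\min_i v((\partial Q/\partial Y_i)(f))$ is finite.
\begin{itemize}
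\item[(a)] If $v(Q(f))>2\mu$, there exists $g\in\cL$ with $Q(g)=0$ and
$v(g-f)\geq v(Q(f))-\mu$.
\item[(b)] If $Q(f)=0$, there exists $k_0\geq0$ such that $f$ is the only
$g\in\cL$ with $Q(g)=0$ and $v(g-f)\geq k_0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $c_i$ be the coefficient of $q^\mu$ in $(\partial Q/\partial Y_i)(f)$, and
put $I(s)=\sum c_is^i\neq0$. Suppose that $v(g-f)>\mu$, $k>\mu$ and
$h\equiv b(\lambda)q^k\pmod{q^{k+1}}$. Taylor's formula gives
\[
Q(g+h)\equiv Q(g)+q^{k+\mu}\,I(k+\partial_\lambda)\,b\pmod{q^{k+\mu+1}}.
\]
The operator $I(k+\partial_\lambda)$ is surjective on $\CC[\lambda]$, so (a)
follows by successive approximation. It is injective if $I(k)\neq0$. This gives
(b), with $k_0$ larger than $\mu$ and all integer roots of $I$.
\end{proof}

\begin{Prop}\label{multprop}
Let $f_1,\ldots,f_m\in\CC[[q]]$ be differentially algebraic. There is a
constant $c$ such that every nonzero polynomial expression of degree at most
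$N$ in $f_1,\ldots,f_m$ has order at most $cN^c$, for all $N\geq1$.
\end{Prop}

\begin{proof}
By the primitive element theorem for differential fields (\cite{Kol}), the
differential field generated by the $f_i$ over $\CC(q)$ has a single generator
$f$. We may take $f\in\CC[[q]]$. Let $d$ be the transcendence degree of this
field over $\CC(q)$, and let $P\in\CC[q,Y_0,\ldots,Y_d]$ be irreducible with
$P(f)=0$. Then $(\partial P/\partial Y_d)(f)\neq0$, and we let $k_0$ be the
constant of Lemma~\ref{newtonlem}.(b) for $P$. For $-1\leq j\leq d$ put
\[
\omega_j(N)=\sup\{v(Q(f)) : Q\in\CC[q,Y_0,\ldots,Y_j],\ \deg Q\leq N,\
Q(f)\neq0\}.
\]
The $f_i$ are rational functions of $q,f,\ldots,\theta^df$. It therefore
suffices to bound $\omega_d(N)$ by a polynomial in $N$. We have
$\omega_{-1}(N)=N$, and we claim that
\begin{equation}\label{omegaeq}
\omega_j(N)\leq N(2\omega+k_0),\qquad\text{where }\omega=\omega_{j-1}(cN^2)
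\end{equation}
and $c$ depends only on $P$. Since $v$ is additive, it is enough to show that
$v(Q(f))\leq2\omega+k_0$ if $Q$ is irreducible of degree at most $N$, involves
$Y_j$, and satisfies $Q(f)\neq0$. Suppose that this fails.

Let $H\in\CC[q,Y_0,\ldots,Y_j]$ have degree $O(N)$ and not be divisible by $Q$.
Taking a resultant, we find a nonzero element of $(Q,H)$ of degree $O(N^2)$
which does not involve $Y_j$. It does not vanish at $f$, because $j-1<d$. Since
$v(Q(f))>\omega$, we obtain
\begin{equation}\label{reseq}
v(H(f))\leq\omega .
\end{equation}

Put $S=\partial Q/\partial Y_j$. By induction on $i\geq1$, the polynomial
$S^{2i-1}Y_{j+i}$ is congruent modulo $(\theta Q,\ldots,\theta^iQ)$ to an
element of $\CC[q,Y_0,\ldots,Y_j]$ of degree at most $(2i-1)N$. Hence, for
$e=2d\deg P$, we have
\[
S^eP\equiv\tilde P\pmod{\theta Q,\ldots,\theta^{d-j}Q}
\]
with $\tilde P\in\CC[q,Y_0,\ldots,Y_j]$ of degree $O(N)$. As $P(f)=0$, we get
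$v(\tilde P(f))\geq v(Q(f))>\omega$. By \eqref{reseq}, $Q$ divides $\tilde P$.

On the other hand, \eqref{reseq} gives $v(S(f))\leq\omega$. By
Lemma~\ref{newtonlem}.(a) there is $g\in\cL$ with $Q(g)=0$ and
$v(g-f)>\omega+k_0$. Then $S(g)\neq0$ and $S(g)^eP(g)=\tilde P(g)=0$. It
follows that $P(g)=0$, and hence $g=f$. This contradicts $Q(f)\neq0$ and proves
\eqref{omegaeq}.
\end{proof}

\section{Twisting by roots of unity}\label{twistsec}

The goal of this section is Theorem~\ref{twistthm}. We prove it over number
fields, with the condition on the radii used in \cite{Fon}. We write $T(r,f)$
for the Nevanlinna characteristic.

\begin{Defi}\label{moddef}
A series $f\in\CC[[q]]$ has {\em moderate growth} in the disc $|q|<R$ if it is
meromorphic there and $T(r,f)=O(\log\frac{R}{R-r})$ as $r\to R$.
\end{Defi}

For example, a series whose coefficients grow polynomially has moderate growth
in the unit disc.

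\begin{Lemma}\label{denomlem}
Let $f$ have moderate growth in $|q|<R$, and let $i\geq0$. There is a constant
$c$ with the following property. For $0<\ve\leq1/2$ there is a function $h$ with
$h(0)=1$ such that $h$ and $h\,\theta^if$ are holomorphic and bounded by
$\ve^{-c}$ on $|q|\leq(1-\ve)R$.
\end{Lemma}

\begin{proof}
Choose $r$ between $(1-\ve/2)R$ and $(1-\ve/4)R$ such that $f$ has no pole on
$|q|=r$. Let $B$ be the Blaschke product of the poles of $f$ in $|q|<r$. Let $O$
be the outer function whose modulus on $|q|=r$ is $1/\max(1,|f|)$. Then $BO$
and $BOf$ are bounded by $1$, and $|B(0)O(0)|=e^{-T(r,f)}$. Put
$h_0=BO/(B(0)O(0))$. The function $h_0^{i+1}\theta^if$ is a polynomial in $h_0$,
$h_0f$ and their derivatives. By Cauchy's estimates we may take $h=h_0^{i+1}$.
\end{proof}

\begin{Thm}\label{twistthm}
Let $K\subset\CC$ be a number field with ring of integers $\cO$, and let
$f\in\cO[[q]]$ be differentially algebraic. Suppose that for every embedding
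$\sigma:K\to\CC$ the series $f^\sigma$ has moderate growth in a disc
$|q|<R_\sigma$, and that $\prod_\sigma R_\sigma\geq1$. Then $f(\zeta q)$ is
algebraic over $\CC\langle f\rangle$ for every root of unity $\zeta$.
\end{Thm}

\begin{proof}
The substitution $q\mapsto\zeta q$ commutes with $\theta$. The conclusion
therefore says that it maps the relative algebraic closure of
$\CC\langle f\rangle$ in $\CC(\!(q)\!)$ to itself. This property is preserved
under products, so we may assume that $\zeta\neq1$ has prime power order. After
extending $K$ we have $\zeta\in K$. The element $\pi=\zeta-1$ is not a unit of
$\cO$.

We may assume that $f$ is not constant. Let $D\geq1$ be the transcendence
degree of $\CC\langle f\rangle$. Suppose that $g=f(\zeta q)$ is transcendental
over this field. For a large integer $N$, the $M=N^{D+1}$ series
\[
f^{a_0}(\theta f)^{a_1}\cdots(\theta^{D-1}f)^{a_{D-1}}\,g^b\in\cO[[q]],
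\qquad 0\leq a_i,b<N,
\]
are linearly independent. We call them $\phi_1,\ldots,\phi_M$. Let
$n_1<\cdots<n_M$ be the orders of the nonzero elements of their span, and put
\[
\Delta=\det\big(\text{coefficient of $q^{n_j}$ in $\phi_i$}\big)_{i,j}
\in\cO\sms\{0\}.
\]
By Proposition~\ref{multprop} we have $\log n_M=O(\log N)$.

We first bound $\Delta$ from above. Passing to an echelon basis shows that
$\Delta$ does not change if all $\phi_i$ are multiplied by the same power
series $h$ with $h(0)=1$. Fix $\sigma$ and put $\ve=1/(n_M+2)$. By
Lemma~\ref{denomlem} we can choose $h$ such that all $h\phi_i^\sigma$ are
holomorphic and bounded by $\ve^{-cN}$ on $|q|\leq(1-\ve)R_\sigma$. Cauchy's
estimates give
\[
|\sigma(\Delta)|\leq M!\,\ve^{-cNM}\prod_j\big((1-\ve)R_\sigma\big)^{-n_j}.
\]
We have $(1-\ve)^{-n_j}\leq3$ and $\prod_\sigma R_\sigma\geq1$. Therefore
\begin{equation}\label{uppereq}
\log|{\rm Norm}_{K/\QQ}\,\Delta|=O(MN\log N).
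\end{equation}

We now show that $\Delta$ is divisible by a high power of $\pi$. The series
$f,\ldots,\theta^Df$ satisfy an irreducible equation over $K$. Let $s$ be the
value of its partial derivative with respect to the last variable. The ring
$A=K[f,\ldots,\theta^Df,1/s]$ is stable under $\theta$ and has dimension $D$.
Let $A_n$ be the span of the monomials of degree at most $n$ in these
generators. Then $\dim A_n=O(n^D)$, and $\theta A_n\subset A_{n+e}$ for some
fixed $e$.

The operators $\binom{\theta}{l}$ preserve $\cO[[q]]$, and
$\zeta^n=\sum_l\pi^l\binom nl$. Hence, for every $k$,
\begin{equation}\label{approxeq}
g^b\equiv\sum_{l<k}\pi^l\binom{\theta}{l}(f^b)\pmod{\pi^k\cO[[q]]}.
\end{equation}
So each $\phi_i$ is congruent modulo $\pi^k$ to an element of
$\cO[[q]]\cap A_{(D+1)N+ek}$. Take $k=\lfloor\delta N^{1+1/D}\rfloor$, where
$\delta>0$ is so small that $\dim A_{(D+1)N+ek}\leq M/2$ for large $N$. The
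matrix defining $\Delta$ then has the form $U+\pi^kU'$, where $U$ and $U'$ have
entries in $\cO$ and $U$ has rank at most $M/2$. Expand the determinant by
linearity in the rows. Every nonzero term takes at least $M/2$ rows from
$\pi^kU'$. It follows that
\[
\log|{\rm Norm}_{K/\QQ}\,\Delta|\geq\tfrac12Mk\log2 .
\]
For large $N$ this contradicts \eqref{uppereq}.
\end{proof}

\begin{Cor}\label{heckecor}
Let $\varphi=(f_1,\ldots,f_m)$ be a nonconstant integral curve of an algebraic
vector field, whose coordinates satisfy the hypotheses of
Theorem~\ref{twistthm}. Let $Y$ be its Zariski closure. For every root of unity
$\zeta$, the Zariski closure of $(\varphi(q),\varphi(\zeta q))$ is a
generically finite self-correspondence of $Y$ which preserves the vector field.
Infinitely many of these correspondences are distinct.
\end{Cor}

\begin{proof}
The field $\CC(Y)$ contains every $\CC\langle f_i\rangle$, so the first
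statement follows from Theorem~\ref{twistthm}. A generically finite
correspondence contains only finitely many curves lying over $\varphi(q)$,
whereas the $\varphi(\zeta q)$ form an infinite set.
\end{proof}

\section{Inverse functions of periods}\label{periodsec}

In this section we fix the setting for the rest of the paper, and derive two
analytic properties of $t$.

Consider a linear differential system over $\CC(x)$ with regular singularities.
Let $S\subset\PP^1$ be a finite set containing the singularities and $\infty$.
Let $\tilde X$ be the universal cover of $X=\PP^1\sms S$, and let $\Pi$ be its
deck group. We denote by $\cE$ the field of meromorphic functions on $\tilde X$
generated over $\CC(x)$ by the solutions, and by $G$ its differential Galois
group. The image of $\Pi$ in $G$ is Zariski dense, and $\cE$ has transcendence
degree $\dim G$ over $\CC(x)$ (\cite{vdPS}). We assume throughout that
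{\em $G^\circ$ is semisimple}. By Deligne (\cite{Del}, \S~4.2) this holds for
the Gau\ss--Manin system of a smooth projective family over a curve, and hence
for its direct image under a finite map to $\PP^1$.

Let $t\in\ZZ[[q]]$ be nonconstant and meromorphic in the unit disc $\DD$. We
also regard $t$ as a function of $\tau\in\HH$, where $q=e^{2\pi i\tau}$. Our
hypothesis is that there exists $\psi\in\cE$ with
\begin{equation}\label{hypeq}
t\circ\psi=x\quad\text{on a nonempty open subset of }\tilde X.
\end{equation}
We may enlarge $S$, and we assume that it contains the value of $t$ at $q=0$.
We write $\psi'={\rm d}\psi/{\rm d}x$. Since $t$ is periodic, $\psi$ is
transcendental over $\CC(x)$.

\begin{Lemma}\label{boundarylem}
\begin{itemize}
\item[(a)] A connected semisimple subgroup of $G$ which fixes $\psi'$ also
fixes $\psi$.
\item[(b)] The function $t$ has no meromorphic continuation across any arc of
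the unit circle.
\end{itemize}
\end{Lemma}

\begin{proof}
The map $g\mapsto g\psi-\psi$ is a homomorphism from the subgroup in (a) to
$\CC$. It is trivial, since the subgroup is perfect.

Suppose that (b) fails. Then $t$ is holomorphic, apart from finitely many
poles, in a simply connected domain of conformal radius greater than $1$ at
$0$. By P\'olya's theorem (\cite{Pol}), an integral series with this property
is a rational function of $q$. So $\theta t$ is algebraic over $\CC(t)$, and
$\psi'$ is algebraic over $\CC(x)$. By (a), $G^\circ$ fixes $\psi$. Then $\psi$
is algebraic, a contradiction.
\end{proof}

\begin{Prop}\label{coverprop}
Let $\HH^\circ=\HH\sms t^{-1}(S)$. The map $t:\HH^\circ\to X$ is an unramified
covering, and $\psi$ maps $\tilde X$ onto $\HH^\circ$.
\end{Prop}

\begin{proof}
Let $\Omega$ be the component of $\psi^{-1}(\HH)$ on which \eqref{hypeq} holds.
Suppose that $\Omega\neq\tilde X$. Near a boundary point of $\Omega$, the set
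$\psi^{-1}(\HH)$ is a finite union of curvilinear sectors, and one of them lies
in $\Omega$. On an edge of this sector we find a point where $\psi$ is finite,
real and unramified. There $x\circ\psi^{-1}$ continues $t$ across the real
axis. This contradicts Lemma~\ref{boundarylem}.(b), so $\Omega=\tilde X$.

Let $B\subset X$ be a disc. Every branch of $\psi$ on $B$ is a section of $t$,
so it maps $B$ isomorphically onto a component of $t^{-1}(B)$. Hence each
component of $t^{-1}(B)$ either is the image of such a section or is disjoint
from $\psi(\tilde X)$. It follows that $\psi(\tilde X)$ is open and closed in
the connected set $\HH^\circ$, and that $B$ is evenly covered.
\end{proof}

Dividing by integer translations, we see that $t:\DD\sms t^{-1}(S)\to X$ is a
covering as well. Let $\Phi$ be its fibre over a base point $x_0$. As a
$\Pi$-set, $\Phi$ is the orbit $\Pi\psi$ modulo the addition of integers. We
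choose smooth loops $\gamma_1,\ldots,\gamma_n$ at $x_0$ which generate $\Pi$.
The next lemma uses the argument of Furstenberg's proof of the Borel density
theorem (\cite{Fur}).

\begin{Lemma}\label{isolem}
There is a constant $c$ such that
$|\Psi|\leq c\sum_i|\gamma_i\Psi\sms\Psi|$ for every finite $\Psi\subset\Phi$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{coverprop} there is $\gamma\in\Pi$ with
$\gamma\psi=\psi+1$. It acts unipotently on $\CC+\CC\psi$, so its unipotent
part $u\in G$ also satisfies $u\psi=\psi+1$. Let $G_1$ be the smallest closed
normal subgroup of $G$ containing $u$. It is connected and semisimple. By
Lemma~\ref{boundarylem}.(a) it is not contained in the stabilizer $H$ of
$\psi'$.

By Chevalley's theorem, $H$ is the stabilizer of a line in a representation of
$G$. This line is not fixed by $G_1$. Projecting away from the $G_1$-invariants,
we obtain a representation $W$ of $G$ with $W^{G_1}=0$ and an $H$-stable line
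in $W$. This gives a $\Pi$-equivariant map $\Phi\to G/H\to\PP(W)$.

Suppose that the lemma fails. Then there are finite sets $\Psi$ for which
$\sum_i|\gamma_i\Psi\sms\Psi|/|\Psi|$ tends to $0$. A weak limit of the images
of their normalized counting measures is a $\Pi$-invariant probability measure
$\nu$ on $\PP(W)$. By the Jordan normal form, every limit point of a
$\gamma$-orbit in $\PP(W)$ lies in $\PP(W^u)$. Poincar\'e recurrence shows that
$\nu$ is supported on $\PP(W^u)$, and hence on all its $\Pi$-translates. The
$\Pi$-conjugates of $u$ generate a Zariski dense subgroup of $G_1$. So $\nu$ is
supported on $\PP(W^{G_1})=\emptyset$, which is absurd.
\end{proof}

\begin{Prop}\label{growthprop}
The series $t$ has moderate growth in the unit disc.
\end{Prop}

\begin{proof}
We give $\PP^1$ the round metric of area $\pi$. Let $A(r)$ be the area of the
image of $|q|<r$ under $t$, and let $\ell(r)$ be the length of the image of
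$|q|=r$. Both are counted with multiplicity.

Let $\rho$ be a rotation of the sphere close to the identity, and let $\Psi$ be
the set of preimages of $\rho x_0$ in $|q|<r$. A lift of the loop
$\rho\gamma_i$ which starts in $\Psi$ and ends outside $\Psi$ meets the circle
$|q|=r$. By Lemma~\ref{isolem}, $|\Psi|$ is therefore bounded by $c$ times the
number of intersections of the parametrized curves $\rho\gamma_i$ with the
image of this circle. By Poincar\'e's formula in integral geometry
(\cite{San}), the integral of this number over all rotations is a constant
times $\ell(r)$. Hence the mean number of sheets over a small fixed disc around
$x_0$ is $O(\ell(r))$. Ahlfors' first covering theorem (\cite{Hay}, Chapter~5)
says that this mean differs from $A(r)/\pi$ by $O(\ell(r))$. We conclude that
$A(r)=O(\ell(r))$.

The Cauchy--Schwarz inequality gives $\ell(r)^2\leq2\pi rA'(r)$. So $-(1/A)'$
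is bounded below by a positive constant, and $A(r)=O(1/(1-r))$. The proposition
follows from the Ahlfors--Shimizu formula
$T(r,t)=\frac1\pi\int_0^rA(s)\,{\rm d}s/s+O(1)$.
\end{proof}

\section{The Fuchsian group attached to $t$}\label{fuchssec}

In this section we prove that $t$ is modular. For $a\in\QQ$ we write
$u_a(\tau)=\tau+a$ and $t_a=t\circ u_a$.

We use the following case of the Ax--Schanuel theorem (\cite{BCFN}, Theorem~A).
Let $P\to Y$ be a principal bundle under a connected semisimple group $H$, with
a flat algebraic connection whose leaves are Zariski dense. Suppose that the
Zariski closure of an irreducible analytic curve in a leaf has dimension at
most $\dim H$. Then the projection of this curve to $Y$ is not Zariski dense.

\begin{Prop}\label{algprop}
For every $a\in\QQ$, the function $t_a$ is algebraic over $\CC(t)$.
\end{Prop}

\begin{proof}
On a small disc in $\HH$ we choose maps $s_0$ and $s_a$ to $\tilde X$ with
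$\psi\circ s_0=\tau$ and $\psi\circ s_a=\tau+a$. The fields $\cE_0=s_0^*\cE$
and $\cE_a=s_a^*\cE$ have transcendence degree $\dim G+1$ over $\CC$. The field
$\cE_0$ contains $\tau$ and $t$, and is stable under ${\rm d}/{\rm d}\tau$. In
particular, $t$ is differentially algebraic. By Proposition~\ref{growthprop}
and Theorem~\ref{twistthm}, the function $t_a$ is algebraic over $\cE_0$.

The field $\cE_a$ contains the algebraically independent elements $\tau$ and
$t_a$, and both are algebraic over $\cE_0$. Therefore
\[
{\rm trdeg}_\CC\,\cE_0\cE_a\leq(\dim G+1)+(\dim G-1)=2\dim G.
\]
Let $X_1\to X$ be the finite cover with function field $\cE^{G^\circ}$. Then
$\cE$ is the function field of a principal $G^\circ$-bundle $P\to X_1$ with
connection, and $\tilde X$ parametrizes a Zariski dense leaf. The pair
$(s_0,s_a)$ defines a curve in a leaf of $P\times P$, whose Zariski closure has
dimension at most $\dim(G^\circ\times G^\circ)$. Its projection to
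$X_1\times X_1$ is therefore not Zariski dense. This is the assertion.
\end{proof}

Let $\cM$ be the field of meromorphic functions on $\HH$ which are algebraic
over $\CC(t)$. By Proposition~\ref{algprop} it is stable under all $u_a$. A
finitely generated subfield of $\cM$ which contains some $t_a$ is the function
field of a compact Riemann surface $C$, and we call $C$ a {\em level}. It comes
with a holomorphic map $\phi_C:\HH\to C$. By Proposition~\ref{coverprop}, this
map is an unramified covering over the complement of a finite set.

For $c\in C$, a small loop around $c$ permutes a nearby fibre of $\phi_C$. Let
$m_C(c)\in\{1,2,\ldots,\infty\}$ be the order of this permutation. We put
\[
Z_C=\{z\in\HH:\ \deg_z\phi_C\neq m_C(\phi_C(z))\},
\]
where $\deg_z$ is the local degree. This is a discrete subset of $\HH$.

\begin{Lemma}\label{levellem}
There is a level $C_0$ with $t\in\CC(C_0)$ such that $Z_C=Z_{C_0}$ for every
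level $C$ which dominates $C_0$.
\end{Lemma}

\begin{proof}
Let $C$ be a level with $t\in\CC(C)$. Composition with $\psi$ identifies
$\CC(C)$ with a field of functions on $\tilde X$. The subgroup $G_C\subset G$
fixing $\cE\cap\CC(C)$ contains $G^\circ$. We choose $C_0$ such that $G_{C_0}$
is minimal. If $C$ dominates $C_0$, then $G_C=G_{C_0}$.

We enlarge $S$ so that $t:C\to\PP^1$ is unramified over $X$. Let
$\Pi_C\subset\Pi_{C_0}\subset\Pi$ be the subgroups corresponding to $C$ and
$C_0$. Both contain the stabilizer of $\psi$, and both have Zariski dense image
in $G_{C_0}$. The fibres of $\phi_C$ and $\phi_{C_0}$ are the orbits
$\Pi_C\psi$ and $\Pi_{C_0}\psi$. By density, an element of $\Pi_C$ acts
trivially on the first orbit if and only if it acts trivially on the second.

Let $c\in C$ lie over $c_0\in C_0$ with ramification index $e$. We choose a
small loop $\gamma\in\Pi_{C_0}$ around $c_0$ such that $\gamma^e$ is a small
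loop around $c$. Then $\gamma^n\in\Pi_C$ if and only if $e\mid n$. If
$\gamma^n$ acts trivially on $\Pi_{C_0}\psi$, it fixes $\psi$, and so
$e\mid n$. Together with the previous paragraph this shows that
$m_{C_0}(c_0)=e\,m_C(c)$. For $z\in\HH$ over $c$ we also have
$\deg_z\phi_{C_0}=e\deg_z\phi_C$. The lemma follows.
\end{proof}

\begin{Prop}\label{latticeprop}
The stabilizer $\Gamma_t$ of $t$ in $\PSL_2(\RR)$ is a lattice, and $t$ is
meromorphic at its cusps. The commensurator of $\Gamma_t$ contains $u_a$ for
all $a\in\QQ$.
\end{Prop}

\begin{proof}
Let $C_a$ be the level given by the map $\phi_{C_0}\circ u_a$. Since $u_a$
preserves $\cM$, we also have $Z_C=Z_{C_a}$ for every $C$ dominating $C_a$.
Taking a level $C$ which dominates both $C_0$ and $C_a$, we find that
\[
Z_{C_0}=Z_C=Z_{C_a}=Z_{C_0}-a .
\]
A discrete set which is stable under all rational translations is empty. Hence
$Z_C=\emptyset$ for every $C$ dominating $C_0$.

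Let $c$ be a point of such a level $C$. If $m_C(c)=\infty$, then $c$ is not in
the image of $\phi_C$. Otherwise, every component of the preimage of a small
punctured disc around $c$ has finite degree, so it is a punctured disc. Its
inclusion in $\HH$ extends over the puncture, because $\HH$ is isomorphic to a
bounded domain. As $Z_C=\emptyset$, the degree equals $m_C(c)$. This shows that
$\phi_C$ is the universal covering of the orbifold $(C,m_C)$, which is of
finite type. Therefore $\phi_C$ is the quotient map by a lattice $\Gamma_C$.

The group $\Gamma_t$ is discrete and contains $\Gamma_{C_0}$, so it is a
lattice. The function $t$ is meromorphic at the cusps since $t\in\CC(C_0)$. If
$C$ dominates $C_0$ and $C_a$, then
$\Gamma_C\subset\Gamma_t\cap u_a^{-1}\Gamma_tu_a$.
\end{proof}

\begin{Thm}\label{modthm}
The series $t$ is a modular function for a congruence subgroup of
$\SL_2(\ZZ)$.
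\end{Thm}

\begin{proof}
By Proposition~\ref{latticeprop}, the lattice $\Gamma_t$ has infinite index in
its commensurator. It is therefore arithmetic (\cite{Mar}, Chapter~IX). Since
it contains $u_1$, some conjugate $g\Gamma_tg^{-1}$ is commensurable with
$\PSL_2(\ZZ)$. After multiplying $g$ by an element of $\PGL_2(\QQ)$, we have
$g\tau=\alpha\tau+\beta$ with $\alpha>0$ and $\beta\in\RR$. The conjugate of
$u_1$ is the translation by $\alpha$, so $\alpha\in\QQ$.

The coefficients of $t$ are real, so $\iota:\tau\mapsto-\bar\tau$ normalizes
$\Gamma_t$. Hence both $\iota$ and
$g\iota g^{-1}:\tau\mapsto-\bar\tau+2\beta$ commensurate $\PSL_2(\ZZ)$. So does
the translation by $2\beta$, and therefore $\beta\in\QQ$. We conclude that
$\Gamma_t$ is commensurable with $\PSL_2(\ZZ)$.

It follows that $t$ is algebraic over $\CC(j)$, and hence over $\QQ(j)$. Choose
a nonzero $P\in\ZZ[j]$ such that $Pt$ is integral over $\ZZ[j]$. For large $k$,
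the series $\eta^{24k}Pt\in\ZZ[[q]]$ is a holomorphic modular form for a
subgroup of finite index of $\SL_2(\ZZ)$. By the theorem of \cite{CDT} recalled
in the introduction, it is a form for a congruence subgroup. The same then
holds for $t$.
\end{proof}

\section{Quasimodularity}\label{quasisec}

We now treat the other functions of the system, such as periods and Yukawa
couplings. We keep the notation of \S~\ref{periodsec} and \S~\ref{fuchssec}.

\begin{Thm}\label{quasithm}
Let $f\in\ZZ[[q]]$ have moderate growth in the unit disc, and suppose that
$f\circ\psi\in\cE$. Then $f$ is algebraic over $\CC(E_2,E_4,E_6)$.
\end{Thm}

\begin{proof}
Let $\Gamma\subset\Gamma_t\cap\PSL_2(\ZZ)$ have finite index, and let $k$ be
its field of modular functions. Let $\cF$ be the smallest field of meromorphic
functions on $\HH$ which contains $k$, $\tau$ and $f$, and is stable under
$\Gamma$ and ${\rm d}/{\rm d}t$. Composition with $\psi$ embeds $\cF$ in
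$\cE k$, and the action of $\Gamma$ is induced by monodromy. Hence $\cF$ is a
Picard--Vessiot extension of $k$. Its Galois group $H$ has semisimple identity
component, and the image of $\Gamma$ is Zariski dense in $H$. After shrinking
$\Gamma$ we may assume that $H$ is connected. Let $\bar\cF$ be the algebraic
closure of $\cF$ in the field of meromorphic functions on $\HH$. It contains
$\cM$ and is stable under $\Gamma$ and ${\rm d}/{\rm d}\tau$.

We claim that $\bar\cF$ is stable under $u_a$ for all $a\in\QQ$. We have
$\CC\langle f\rangle\subset\cF$, so Theorem~\ref{twistthm} gives
$f\circ u_a\in\bar\cF$. Put $\Gamma'=\Gamma\cap u_a\Gamma u_a^{-1}$. For
$\gamma\in\Gamma'$ we obtain
\[
(f\circ\gamma)\circ u_a=(f\circ u_a)\circ(u_a^{-1}\gamma u_a)\in\bar\cF .
\]
Since $\Gamma'$ is still Zariski dense in $H$, the functions $f\circ\gamma$ and
$\tau$ generate $\cF$ as a differential field over $k$. The claim follows.

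The $u_a$ and $\Gamma$ generate $\PSL_2(\QQ)$. This group therefore acts on
$\bar\cF$, preserving $\cM$. The Lie algebra $\mathfrak h$ of $H$ consists of
the $\cM$-linear derivations of $\bar\cF$ which commute with
${\rm d}/{\rm d}t$. This condition does not change if $t$ is replaced by
another nonconstant element of $\cM$. We obtain a representation $\rho$ of
$\PSL_2(\QQ)$ on $\mathfrak h$ which extends the adjoint action of $\Gamma$.

The matrix $\rho(u_a)$ is conjugate to $\rho(u_a)^4$. So its eigenvalues are
roots of unity, of order dividing a number $m$ which depends only on $\dim H$.
It follows that $\rho(u_a)=\rho(u_{a/m})^m$ is unipotent, and that
$\rho(u_a)=\exp(a\log\rho(u_1))$. Every element of $\SL_2(\QQ)$ is a product of
four elementary matrices, alternately lower and upper triangular. Hence the
Zariski closure of the image of $\rho$ has dimension at most $4$. Since $H$ is
semisimple, we get $\dim H\leq3$.

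Thus $\bar\cF$ has transcendence degree at most $4$ over $\CC$. It contains
$\tau,E_2,E_4,E_6$, which are algebraically independent (\cite{Mah}). So $f$ is
algebraic over $\CC(\tau,E_2,E_4,E_6)$. Finally, $\tau$ is transcendental over
any field of periodic functions, so the relation may be chosen without $\tau$.
\end{proof}

\section{Mirror maps}\label{mirrorsec}

In this section we specialize to mirror maps. Let $L$ be an irreducible
Fuchsian operator over $\CC(x)$ of order $n\geq2$, all of whose local exponents
at $x=0$ are zero. It has unique solutions $y_0\in1+x\CC[[x]]$ and
$y_1\in y_0\log x+x\CC[[x]]$. The {\em mirror map} of $L$ is the series
$x=t(q)$ inverse to $q=\exp(y_1/y_0)$. We denote by $V$ the space of solutions,
and by $G$ the image of the differential Galois group of $L$ in $\PGL(V)$.

\begin{Cor}\label{mirrorcor}
Suppose that the mirror map $t$ of $L$ has integer coefficients. If $t$ is
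meromorphic in the unit disc, then it is a modular function for a congruence
subgroup, and $G$ has Lie algebra $\mathfrak{sl}_2$. In particular, if
$\dim G>3$, the radius of convergence of $t$ is less than $1$.
\end{Cor}

\begin{proof}
Since $L$ is irreducible, $V$ is a semisimple module under the identity
component of the Galois group. This component contains the local monodromy at
$0$, which is a single unipotent Jordan block. Hence it acts irreducibly, and
$G^\circ$ is semisimple. It is even simple, because a tensor product of two
unipotent matrices of size at least $2$ has more than one Jordan block.

The system with solution space ${\rm End}(V)$ has Galois group $G$, and its
field of solutions contains $\psi=y_1/(2\pi i\,y_0)$. So Theorem~\ref{modthm}
applies. A subgroup of finite index of the monodromy group now acts on $\psi$
by M\"obius transformations. Therefore $G^\circ$ fixes the Schwarzian
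derivative of $\psi$, and acts on $\psi$ through a homomorphism to
$\PSL_2(\CC)$. This homomorphism is nontrivial, as $\psi$ is transcendental.
The corollary follows since $G^\circ$ is simple.
\end{proof}

The last statement applies, for example, to every operator of order $4$ with
Galois group ${\rm Sp}_4$ and integral mirror map, whatever the number of its
singularities.

The linear differential equation was used to deduce modularity from the
correspondences of Corollary~\ref{heckecor}. We do not know how to do this for
a general vector field.

\begin{Question}
Let $f\in\ZZ[[q]]$ be differentially algebraic and of moderate growth in the
unit disc. Is $f$ algebraic over $\CC(q,E_2,E_4,E_6)$?
\end{Question}

\end{document}
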